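\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[textwidth=15cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\rm m}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\lc}{lc}

\begin{document}

\title{On fewnomial roots of equations of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fuchs, Mantova and Zannier proved that if $f(x,y)$ has $l$ terms in $x$ and is monic of degree $d$ in $y$, then the number of terms of a polynomial $g(x)$ with $f(x,g(x))=0$ is bounded in terms of $d$ and $l$. Their method gives a bound of iterated exponential shape.

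We show that the degree plays no role: $g(x)$ has at most $(2l)^{13l^2}$ terms, whatever $d$ is. The same uniformity holds for rational roots of non-monic equations, and for all factors of $f$ of a given degree in $y$. The main step shows that, apart from factors which are visibly sparse, a lacunary equation may be replaced by one of bounded degree in $y$ involving no new powers of $x$.
\end{abstract}

\maketitle

\section{Introduction}

We study roots and factors of polynomials
\[
f(x,y)=\sum_h a_h(y)x^h\in\C[x,y]
\]
which are \emph{fewnomials} in $x$. The \emph{support} of $f$ is the set of $h$ with $a_h\ne0$, and its cardinality is the \emph{number of terms of $f$ in $x$}. Nothing is assumed about the polynomials $a_h(y)$.

The subject began with the conjecture of \textsc{Erd\H{o}s} \cite{E} and \textsc{R\'enyi} that the number of terms of $g(x)^2$ controls that of $g(x)$. \textsc{Schinzel} \cite{S87} proved it for all powers, and a singly exponential estimate was later found by Schinzel and \textsc{Zannier} \cite{SZ}. Zannier \cite{Z08} treated arbitrary compositions $p(g(x))$, and \textsc{Karolus} \cite{K} made that argument explicit. Finally, \textsc{Fuchs}, \textsc{Mantova} and Zannier \cite[Thm.\ 1.1]{FMZ} dealt with general equations: \emph{if $f$ has $l$ terms in $x$ and is monic of degree $d$ in $y$, then its roots in $\C[x]$ have at most $B(d,l)$ terms.}

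In one respect the result for compositions remained stronger than the general one. Its bound does not depend on $\deg p$, because this degree is itself bounded outside trivial cases; see \cite{Z07}, and \cite{FZ} for rational functions. For general $f$ the degree enters the results of \cite{FMZ}, as well as the factorization theorems which \textsc{Amoroso} and \textsc{Sombra} \cite{AS} derived from them. For trinomials, on the other hand, Schinzel \cite{S93} described reducibility over $\C(y)$ with no restriction on the coefficients.

\subsection{Main results}

We remove the dependence on the degree for every $l$, with an explicit bound. Put
\[
B(l):=(2l)^{13l^2}.
\]

\begin{thm}\label{thm:main}
Let $f\in\C[x,y]$ be monic in $y$, of any degree, with at most $l$ terms in $x$. Then every $g\in\C[x]$ such that $f(x,g(x))=0$ has at most $B(l)$ terms.
\end{thm}

The root $(x^n-1)/(x-1)$ of $(x-1)y-(x^n-1)$ shows that `monic' cannot be omitted. Without it one has the following, where the two polynomials need not be coprime.

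\begin{thm}\label{thm:rat}
Let $f\in\C[x,y]$ be nonzero, with at most $l$ terms in $x$. Then every $g\in\C(x)$ such that $f(x,g(x))=0$ is a ratio of two polynomials with at most $B(l)$ terms each.
\end{thm}

Both statements are the case $e=1$ of a theorem on factors, in which only the degree of the factor appears.

\begin{thm}\label{thm:factor}
Let $f\in\C[x,y]$ be nonzero, with at most $l$ terms in $x$, and let $\phi\in\C(x)[y]$ be a monic divisor of $f$ of degree $e\ge1$. Then there is a nonzero $q\in\C[x]$ such that $q\phi$ lies in $\C[x,y]$ and has at most
\[
(2el)^{13el^2}
\]
terms in $x$. If $f$ is monic in $y$, one may take $q=1$.
\end{thm}

Some dependence on $e$ is necessary, since $y^{e+1}-x^{e+1}$ has the factor $y^e+xy^{e-1}+\dots+x^e$.

\subsection{Compositions and sparse multiples}

The theorems on compositions, \cite[Thm.\ 1]{Z08} and \cite[Thm.\ 1.7]{FMZ}, now become direct special cases, including their uniformity in the outer function.

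\begin{cor}\label{cor:comp}
Let $p,g\in\C(x)$ be non-constant. If $p(g(x))=P(x)/Q(x)$, where the polynomials $P,Q$ have at most $l$ terms altogether, then $g$ is a ratio of two polynomials with at most $B(l)$ terms. If $p,g$ are polynomials and $p(g(x))$ has at most $l$ terms, then $g$ has at most $B(l+1)$ terms.
\end{cor}

In the next application no equation is given in advance, so there is no degree on which a bound could depend.

\begin{cor}\label{cor:fibre}
Let $g\in\C[x]$ be non-constant. Suppose that for uncountably many $c\in\C$ the polynomial $g(x)-c$ divides some nonzero polynomial with at most $l$ terms. Then $g$ is a ratio of two polynomials with at most $B(l)$ terms.
\end{cor}

Conversely, if $g=P/Q$ then $g-c$ divides $P-cQ$. So the ratios of fewnomials are precisely the polynomials whose general fibre has a sparse multiple.

\subsection{Proof methods and quantitative issues}

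The proof has two independent parts, and does not use the results of \cite{FMZ}.

The first part lowers the degree in $y$. As in \cite{Z07,FZ}, we compare the conjugates of $x$ over $\C(y)$ through the $S$-unit theorem for function fields. Here all the $a_h(y)$ are unknown, so that $l$ conjugates are needed to eliminate them, and the difficulty is to choose these conjugates well.

The second part treats a given degree $d$ and gives the bound $4d(64d^4)^l$, which is preferable to $B(l)$ for small $d$. It draws on several known ideas. The introduction of a second variable by simultaneous approximation of the exponents comes from \cite{S87,SZ}. Tangencies with a branch curve were exploited by \textsc{Corvaja} and Zannier \cite{CZ}. The use of the Hodge index theorem to force components of a curve to meet is classical, see \cite{R}.

One would like a bound $C^l$ in Theorem \ref{thm:main}, with $C$ absolute, as is known for pure powers \cite{SZ}. We have not obtained this, and we do not claim that $B(l)$ has the right order of growth.

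\section{Reductions}

The two parts just mentioned are the following propositions, which will be combined in Section \ref{sec:proof}. For a nonzero $f\in\C[x,y]$ we write $\lc(f)\in\C[x]$ for its leading coefficient with respect to $y$.

\begin{prop}\label{prop:lower}
Let $l\ge2$ and let $f\in\C[x,y]$ be nonzero, with at most $l$ terms in $x$. Let $\phi\in\C[x,y]$ be an irreducible factor of $f$, of degree $e\ge1$ in $y$. Then at least one of the following holds:
\begin{enumerate}
\item[(a)] $\phi(x,y)=\phi_0(x^m,y)$ for some $m\ge1$ and some polynomial $\phi_0$ with $\deg_x\phi_0\le(2l)^{(l-1)(l-2)}$;
\item[(b)] $\phi$ divides a nonzero $f^*\in\C[x,y]$ whose support is contained in that of $f$, with $\lc(f^*)=\lc(f)$ and
\[
\deg_yf^*\le d_0:=8e^2l^5(l!)^2.
\]
\end{enumerate}
\end{prop}

An alternative such as (a) is unavoidable, as one sees from $\phi=y-x$ and $f=y^n-x^n$.

\begin{prop}\label{prop:bounded}
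Let $H$ be a set of at most $l$ integers, let $s\ge1$ be an integer, and let
\[
f=y^d+A_1(x)y^{d-1}+\dots+A_d(x)\in\C[x,y].
\]
Suppose that every exponent occurring in $A_i$ is a sum of at most $is$ elements of $H$, with repetitions allowed. Then every root $g\in\C[x]$ of $f$ has at most $4d(64sd^4)^l$ terms.
\end{prop}

\section{Introduction to the proof}

We illustrate Proposition \ref{prop:lower} on a trinomial $f=a_0(y)+a_1(y)x^M+a_2(y)x^N$, $0<M<N$, with a polynomial root $g$ of degree $n$. All solutions $\xi$ of $g(\xi)=y$ satisfy $f(\xi,y)=0$. Hence for any three of them
\[
\det\,(1,\xi_i^M,\xi_i^N)_{i=0,1,2}=0.
\]
The $a_h$ have disappeared, and we are left with an $S$-unit equation with six terms. If the ratios of the $\xi_i$ are far from being multiplicatively dependent, this equation forces $N=O(n)$. Since $(a_0:a_1:a_2)$ is given by minors of the same matrix, its degree is $O(N/n)$, which is then bounded.

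We have little information on multiplicative relations among the conjugates. What we use instead is that their divisors form a homogeneous finite metric space. A packing argument then produces enough independence, unless there are few conjugates up to roots of unity.

\medskip

For Proposition \ref{prop:bounded}, take $\alpha\in\R$ such that $\alpha p$ is very close to an integer $r$ for every exponent $p$ of $f$, and replace $x^p$ by $x^pz^r$. The new equation defines a cover of $\Gm^2$ with a section above $z=1$. The Newton polygon of its branch curve lies in a thin strip, so this curve has few tangencies with $z=1$. The Hodge index theorem shows that a section would require many. Thus the cover is unramified, and the exponents of $g$ inherit the approximation property. Since this happens for a large set of $\alpha$, there can only be few such exponents.

\section{Independent points and unit equations}

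The following lemma will select the conjugates.

\begin{lem}\label{lem:select}
Let $l\ge2$ and let $\X$ be a finite subset of a real normed space, such that the isometries of $\X$ act transitively on it. If $\#\X>(2l)^{(l-1)(l-2)}$, then there are $u_0,\dots,u_{l-1}\in\X$ such that the vectors $w_i:=u_i-u_0$, $i\ge1$, are nonzero and satisfy
\begin{equation}\label{eq:indep}
\Big\|w_j-\sum_{i=1}^{j-1}c_iw_i\Big\|\ge\frac1{4l^2}\max_{1\le i\le j}\|w_i\|
\end{equation}
for $1\le j\le l-1$ and all $c_i\in[-l,l]$.
\end{lem}

\begin{proof}
After a translation we may assume that $u_0=0\in\X$. Let $\nu(t)$ be the number of points of $\X$ at distance $<t$ from a given point of $\X$; it does not depend on that point. We choose the $w_j$ inductively, requiring also that $t_j:=\max_{i\le j}\|w_i\|$ satisfy
\[
\nu(t_j)\le(2l)^{j(j-1)}.
\]
For $w_1$ we take a nonzero point of $\X$ of least norm, so that $\nu(t_1)=1$.

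Let $2\le j\le l-1$ and $t:=t_{j-1}$. Let $\mathcal C$ be the set of sums $\sum_{i<j}c_iw_i$ with $|c_i|\le l$, and let $\mathcal N$ be the set of points of $\X$ at distance $<t/4$ from $\mathcal C$. Cutting $[-l,l]^{j-1}$ into cubes of side $1/(2l)$, we cover $\mathcal C$ by $(2l)^{2(j-1)}$ sets of diameter at most $t/2$. Two points at distance $<t/4$ from the same such set are at distance $<t$ from each other. Therefore
\[
\#\mathcal N\le(2l)^{2(j-1)}\nu(t)\le(2l)^{j(j-1)}<\#\X.
\]
Let $w_j$ be a point of $\X\setminus\mathcal N$ of least norm. Then $\nu(\|w_j\|)\le\#\mathcal N$, which gives the bound for $\nu(t_j)$. The distance $\delta$ from $w_j$ to $\mathcal C$ satisfies $t\le4\delta$, and so $\|w_j\|\le\delta+l(l-2)t\le4l^2\delta$. This proves \eqref{eq:indep}.
\end{proof}

For a function field $E/\C$ in one variable and $u\in E^*$ we put $\deg_Eu=\frac12\sum_P|v_P(u)|$, where $P$ runs over the places of $E$. This is $[E:\C(u)]$ if $u$ is non-constant. We need the following weak form of the theorem of \textsc{Brownawell}--\textsc{Masser} \cite{BM} and \textsc{Voloch} \cite{V}.

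\begin{lem}\label{lem:bm}
Let $E/\C$ have genus $\mathfrak g$, let $S$ be a finite set of places, and let $z_1,\dots,z_M$ be $S$-units with $z_1+\dots+z_M=0$ and no vanishing proper nonempty subsum. Then for all $a,b$
\[
\deg_E(z_a/z_b)\le\tfrac12M^2(2\mathfrak g+\#S).
\]
\end{lem}

The ratios of the conjugates may have much smaller degree than the conjugates themselves. It is therefore essential to bound the right-hand side in terms of the ratios.

\begin{lem}\label{lem:euler}
Let $E=\C(\xi,\rho_1,\dots,\rho_j)$, $j\ge1$, where $\xi$ and the $\rho_i$ are non-constant and each $\rho_i$ is algebraic of degree at most $\kappa$ over $\C(\xi)$. Let $\mathfrak g$ be the genus of $E$, and $S$ the set of zeros and poles of $\xi,\rho_1,\dots,\rho_j$. Then
\[
2\mathfrak g+\#S\le4\kappa\sum_{i=1}^j\deg_E\rho_i.
\]
\end{lem}

\begin{proof}
Put $\chi=2\mathfrak g-2+\#S$, and define $S_i$ and $\chi_i$ in the same way for $E_i=\C(\xi,\rho_i)$. Let $a=\deg_{E_i}\xi\le\kappa$ and $b=\deg_{E_i}\rho_i$. The genus of $E_i$ is at most $(a-1)(b-1)$, and $\#S_i\le2a+2b$. Hence $\chi_i\le2ab$, and so
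\begin{equation}\label{eq:chi-i}
[E:E_i]\chi_i\le2\kappa\deg_E\rho_i.
\end{equation}

For a place $P$ of $E$ with $\xi(P)\in\C^*$, let $r_P$ be its ramification index over $\C(\xi)$. Set $\beta(P)=1$ if $P\in S$, and $\beta(P)=1-1/r_P$ otherwise. Define $r_{P_i}$ and $\beta(P_i)$ likewise for the place $P_i$ of $E_i$ below $P$, using $S_i$. The Riemann--Hurwitz formula gives
\[
\chi=\sum_Pr_P\beta(P),\qquad [E:E_i]\chi_i=\sum_Pr_P\beta(P_i),
\]
both sums being over the places of $E$ with $\xi(P)\in\C^*$. If $P\in S$, then $P_i\in S_i$ for some $i$. Moreover $r_P$ is the least common multiple of the $r_{P_i}$, whence $1-1/r_P\le\sum_i(1-1/r_{P_i})$. Thus $\beta(P)\le\sum_i\beta(P_i)$ in all cases. By \eqref{eq:chi-i} we get $\chi\le2\kappa\sum_i\deg_E\rho_i$. The last quantity is at least $2$, and the lemma follows.
\end{proof}

\section{Lowering the degree}

In this section we prove Proposition \ref{prop:lower}, assuming that (a) fails. Then $n:=\deg_x\phi\ge1$, and $\phi$ is irreducible as a polynomial in $x$ over $k:=\C(y)$. Let $E$ be its splitting field over $k$. The roots $\xi\in E$ are non-constant, since $\phi$ is irreducible and $e\ge1$, and they satisfy
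\begin{equation}\label{eq:degxi}
\deg_E\xi=[E:k]\,e/n.
\end{equation}

We give the space of real divisors of $E$ the norm $\|\sum c_PP\|=\frac12\sum|c_P|$, so that $\|\dv u\|=\deg_Eu$. Let $\X$ be the set of divisors of the roots. The Galois group of $E/k$ acts on $\X$ transitively and isometrically.

Two roots have the same divisor exactly when they are of the form $\xi,c\xi$ with $c\in\C^*$. In this case $\phi(cx,y)$ and $\phi(x,y)$ are irreducible over $k$, have a common root, and have the same nonzero constant term, so they are equal. The $c$ with $\phi(cx,y)=\phi(x,y)$ form the group of $m$-th roots of unity for some $m$. Hence $\phi=\phi_0(x^m,y)$, and as (a) fails,
\begin{equation}\label{eq:many}
\#\X=n/m=\deg_x\phi_0>(2l)^{(l-1)(l-2)}.
\end{equation}

Call a finite set $H$ of non-negative integers a \emph{circuit} if it is the support of a nonzero multiple of $\phi$ in $k[x]$, and no proper subset has this property. Then $\#H\ge2$, and the multiple is unique up to a factor in $k^*$.

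\begin{lem}\label{lem:diam}
If $H$ is a circuit with at most $l$ elements, then
\[
N:=\max H-\min H\le8l^4(l!)^2en.
\]
\end{lem}

\begin{proof}
Since \eqref{eq:many} persists when $l$ is decreased, we may assume that $\#H=l$. Let $\sum_{h\in H}a_hx^h$ be the corresponding multiple of $\phi$. Split $H$ at its largest gap into a lower part $H'$ and an upper part $H''$. This gap is at least $N/l$.

By Lemma \ref{lem:select} there are roots $\xi_0,\dots,\xi_{l-1}$ such that the divisors $w_i$ of $\rho_i:=\xi_i/\xi_0$, $i\ge1$, are nonzero and satisfy \eqref{eq:indep}. The $l$ vectors $\mathbf v_i=(\xi_i^h)_{h\in H}\in E^H$ are orthogonal to $\mathbf a=(a_h)$, and hence linearly dependent. Let $j\ge1$ be the least index such that $\mathbf v_j$ lies in the span of $\mathbf v_0,\dots,\mathbf v_{j-1}$.

For each $J\subseteq H$ with $\#J=j+1$, the corresponding minor of $(\mathbf v_0,\dots,\mathbf v_j)$ vanishes:
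\begin{equation}\label{eq:det}
\sum_\sigma z_\sigma=0,\qquad z_\sigma=\pm\prod_{i=0}^j\xi_i^{\sigma(i)},
\end{equation}
where $\sigma$ runs over the bijections $\{0,\dots,j\}\to J$. We partition each of these sums into minimal vanishing subsums.

We claim that, for some $J$, one of the subsums contains terms $z_\sigma,z_{\sigma'}$ with $\sigma(j)\in H'$ and $\sigma'(j)\in H''$. Otherwise, for every $J$, the terms of \eqref{eq:det} with $\sigma(j)\in H'$ would add up to zero. These partial sums are the maximal minors of $(\mathbf v_0,\dots,\mathbf v_{j-1},\mathbf v_j')$, where $\mathbf v_j'$ is obtained from $\mathbf v_j$ by setting the coordinates in $H''$ equal to zero. As $\mathbf v_0,\dots,\mathbf v_{j-1}$ are independent, $\mathbf v_j'$ would lie in their span, and so be orthogonal to $\mathbf a$. Thus $\sum_{h\in H'}a_h\xi_j^h=0$, and $\phi$ would divide $\sum_{h\in H'}a_hx^h$. This is impossible because $H$ is a circuit, and the claim follows.

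Take such a pair, and put $b_i=\sigma'(i)-\sigma(i)$ and $t=\max_{1\le i\le j}\|w_i\|>0$. Since $b_0+\dots+b_j=0$, we have $z_{\sigma'}/z_\sigma=\pm\rho_1^{b_1}\cdots\rho_j^{b_j}$. Also $b_j\ge N/l$ and $|b_i|\le N\le lb_j$. So \eqref{eq:indep} gives
\begin{equation}\label{eq:low}
\deg_E(z_{\sigma'}/z_\sigma)=\|b_1w_1+\dots+b_jw_j\|\ge\frac{Nt}{4l^3}.
\end{equation}

On the other hand, each $\rho_i$ lies in $\C(\xi_0,y,\xi_i)$, which has degree at most $en$ over $\C(\xi_0)$. We apply Lemmas \ref{lem:bm} and \ref{lem:euler} in the field $E'=\C(\xi_0,\rho_1,\dots,\rho_j)$, with $M\le l!$ and $\kappa=en$. After multiplying by $[E:E']$ we obtain
\[
\deg_E(z_{\sigma'}/z_\sigma)\le2(l!)^2en\sum_{i=1}^j\deg_E\rho_i\le2(l!)^2en\,lt.
\]
Comparison with \eqref{eq:low} proves the lemma.
\end{proof}

\begin{lem}\label{lem:circuit}
A circuit $H$ with at most $l$ elements is the support of a multiple of $\phi$ in $\C[x,y]$ of degree at most $d_0$ in $y$.
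\end{lem}

\begin{proof}
Normalize the multiple $\sum_{h\in H}a_hx^h$ so that the $a_h$ are polynomials in $y$ without common factor, and let $d$ be their largest degree. By Gauss's lemma it is a multiple of $\phi$ in $\C[x,y]$.

The kernel of the natural map $k^H\to k[x]/(\phi)$ is spanned by $\mathbf a=(a_h)$. Extending scalars to $E$, we see that the vectors $(\xi^h)_{h\in H}$, for $\xi$ a root of $\phi$, span the hyperplane orthogonal to $\mathbf a$. Hence $\mathbf a$ is proportional to the vector of signed maximal minors of some $\#H-1$ of them.

Consider the projective height $-\sum_P\min_iv_P(z_i)$ of a vector $(z_i)$ over $E$. It equals $d[E:k]$ for $\mathbf a$, and $N\deg_E\xi$ for $(\xi^h)_{h\in H}$. The height of the vector of minors is at most the sum of the heights of the rows. So \eqref{eq:degxi} and Lemma \ref{lem:diam} give $d\le lNe/n\le d_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
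Consider the $k$-vector space of the multiples of $\phi$ in $k[x]$ whose support is contained in that of $f$. It is spanned by its nonzero elements of minimal support. By Lemma \ref{lem:circuit}, it has a basis $f_1,\dots,f_r\in\C[x,y]$ with $d_i:=\deg_yf_i\le d_0$. Choose such a basis with $d_1+\dots+d_r$ minimal.

The $\lc(f_i)$ are then linearly independent over $\C$. Indeed, given a nontrivial relation $\sum c_i\lc(f_i)=0$, choose $i_0$ with $c_{i_0}\ne0$ and $d_{i_0}$ largest. Replacing $f_{i_0}$ by $\sum c_iy^{d_{i_0}-d_i}f_i$ would lower the sum of the degrees.

Now write $bf=\sum b_if_i$ with $b,b_i\in\C[y]$ and $b$ monic. By the independence just proved, the terms of highest degree in $y$ on the right do not cancel. Hence $\lc(f)=\sum c_i\lc(f_i)$ for some $c_i\in\C$, and $f^*:=\sum c_iy^{d_0-d_i}f_i$ satisfies (b).
\end{proof}

\section{Lifting a root to two variables}

We turn to Proposition \ref{prop:bounded}. Fix $\alpha\in\R$, and call $r-\alpha p$ the \emph{weight} of the monomial $x^pz^r$. For a nonzero $A\in\C[x^{\pm1},z^{\pm1}]$, let $\omega(A)$ be the difference between the largest and the smallest weight of its monomials. Let $\lambda(A)$ be the corresponding difference for the exponents of $x$. Both functions are non-negative and additive on products, and the Newton polygon of $A$ has area at most $\omega(A)\lambda(A)$.

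If $\omega(A)<1$, distinct monomials of $A$ have distinct exponents of $x$. Therefore:
\begin{equation}\label{eq:thin}
\parbox{0.85\textwidth}{if $\omega(A)<1$, then $A(x,1)$ is nonzero and has exactly $\lambda(A)$ zeros in $\C^*$, counted with multiplicity; moreover $\lambda(A)\ge1$ unless $A$ is a unit.}
\end{equation}

We shall use \textsc{Mumford}'s intersection theory for Weil divisors on a normal projective surface $W$ (see \cite{M,Sa}). It is defined by numerical pullback to a resolution, and satisfies the projection formula and the Hodge index theorem. For effective divisors with no common component, the intersection number is a sum of non-negative local terms, which are bilinear and agree with the usual ones when one divisor is Cartier. For every irreducible curve $\Gamma\subset W$ one has
\begin{equation}\label{eq:adj}
(K_W+\Gamma)\cdot\Gamma\ge-2.
\end{equation}
Indeed, on the minimal resolution $W'$ the pullback of $K_W+\Gamma$ is $K_{W'}+\Gamma'+\mathcal E$, where $\Gamma'$ is the strict transform and $\mathcal E$ is an effective exceptional $\mathbb Q$-divisor. The left side of \eqref{eq:adj} is then $2p_a(\Gamma')-2+\mathcal E\cdot\Gamma'$.

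\begin{lem}\label{lem:lift}
Let $F=y^d+A_1y^{d-1}+\dots+A_d$ with $A_i\in\C[x^{\pm1},z^{\pm1}]$, and let $0<\varepsilon\le1/(64d^4)$. Suppose that all monomials of $A_i$ have weight in $[-i\varepsilon,i\varepsilon]$, and that $F(x,1,g(x))=0$ for some $g\in\C[x]$. Then there is an integer $m$, $1\le m\le d$, such that $\dist(m\alpha p,\Z)\le m\varepsilon$ for every exponent $p$ occurring in $g$.
\end{lem}

\begin{proof}
The least weight, and minus the largest weight, define two valuations on $\C(x,z)$. The hypothesis on the $A_i$ means that every root of $F$ has value at least $-\varepsilon$ for all extensions of both valuations. It is therefore inherited by the monic factors of $F$, and we may assume that $F$ is irreducible. It also shows that the discriminant of $F$ satisfies
\[
\omega(\disc F)\le2d(d-1)\varepsilon\le\eta:=\frac1{32d^2}.
\]
Every divisor $A$ of $\disc F$ then has $\omega(A)\le\eta$, and \eqref{eq:thin} applies to it.

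\medskip\noindent\emph{The cover.}
Let $X\supset\Gm^2$ be a smooth projective toric surface whose fan refines the normal fans of the Newton polygons of $\disc F$ and of $z-1$. Write $\partial X$ for its boundary, and $V(A)$ for the closure in $X$ of the divisor of $A$ on $\Gm^2$. The curve $C=V(z-1)$ is a projective line which meets $\partial X$ transversally at two points. For $A$ dividing $\disc F$, the expression of intersection numbers as mixed areas \cite[\S5.4]{F} gives
\begin{equation}\label{eq:toric}
C^2=0,\qquad C\cdot V(A)=\lambda(A),\qquad V(A)^2\le2\eta\lambda(A).
\end{equation}
By \eqref{eq:thin}, all intersections of $C$ with $V(A)$ lie in $\Gm^2$.

Let $G$ be a root of $F$, and let $\pi:W\to X$ be the normalization of $X$ in $\C(x,z,G)$. It is a finite map of degree $d$. Since $\disc F$ does not vanish on $z=1$, the root $g$ of $F(x,1,y)$ is simple. It defines a component $C_1$ of $\pi^{-1}(C)$ on which $G$ restricts to $g$, and which maps birationally, hence isomorphically, onto $C$.

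Let $R_i$ be the ramified prime divisors of $W$ not lying over $\partial X$, with ramification indices $m_i\ge2$, and put $R=\sum(m_i-1)R_i$. If $\partial W$ is the reduced preimage of $\partial X$, then $K_X\sim-\partial X$ gives
\begin{equation}\label{eq:can}
K_W\sim R-\partial W.
\end{equation}
We claim that $R=0$. Suppose not. The divisor $D:=\pi_*R$ is defined on $\Gm^2$ by the discriminant of the integral closure, so $D=V(A)$ for a divisor $A$ of $\disc F$. Let $\Delta$ be the product of the distinct irreducible factors of $A$, and put
\[
w:=\lambda(A)=R\cdot\pi^*C\ge1,\qquad I:=R\cdot C_1\ge0.
\]
We shall prove two incompatible inequalities for $I$.

\medskip\noindent\emph{There are few tangencies.}
By purity, the branch locus of $\pi$ is contained in $V(\Delta)\cup\partial X$. Let $P\in C$ be a point other than a multiple zero of $\Delta(x,1)$ in $\C^*$. Near $P$ the branch locus is empty, or a smooth curve transversal to $C$. So at each point above $P$ the map $\pi$ has the analytic form $(u,v)\mapsto(u^\mu,v)$, with $C=\{v=0\}$. At the point of $C_1$ we must have $\mu=1$, because $C_1\to C$ is an isomorphism. Consequently $\partial W\cdot C_1=2$, and $R$ meets $C_1$ only above the multiple zeros of $\Delta(x,1)$ in $\C^*$.

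Let $\mu_1,\mu_2,\ldots\ge2$ be the multiplicities of these zeros. Since $R\le\pi^*V(\Delta)$, comparison of the local intersection numbers gives
\[
I\le\sum_j\mu_j\le2\sum_j(\mu_j-1).
\]

Put $\theta=x\,\partial/\partial x$. The polynomials $\Delta$ and $\theta\Delta$ are coprime. For a common irreducible factor $\Delta_0$ would divide $\theta\Delta_0$, and the quotient would be constant, by comparison of Newton polygons. This would force $\lambda(\Delta_0)=0$, contrary to \eqref{eq:thin}.

At the point of $C$ given by the $j$-th multiple zero, the intersection multiplicity of $\Delta$ and $\theta\Delta$ is at least the length of the local ring modulo $(\Delta,\theta\Delta,z-1)$, which is $\mu_j-1$. By the Kushnirenko--Bernstein theorem \cite[\S5.5]{F}, the sum of these multiplicities is at most twice the area of the Newton polygon of $\Delta$, so at most $2\eta w$. Hence
\begin{equation}\label{eq:few}
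I\le4\eta w=\frac{w}{8d^2}.
\end{equation}

\medskip\noindent\emph{There are many tangencies.}
By \eqref{eq:adj} and \eqref{eq:can}, we have $(R+\Gamma)\cdot\Gamma\ge\partial W\cdot\Gamma-2$ for every irreducible curve $\Gamma$. For $\Gamma=C_1$ this reads
\[
C_1^2\ge-I.
\]
For $\Gamma=R_i$ it gives $R\cdot R_i\ge-2$ when $R_i^2<0$. When $R_i^2\ge0$ we have $R\cdot R_i\ge0$ anyway. Moreover $R_i\cdot\pi^*C\ge1$ by \eqref{eq:thin} and \eqref{eq:toric}, so $\sum(m_i-1)\le w$. Therefore
\[
R^2\ge-2w.
\]

Put $Z=dC_1-\pi^*C$ and $Y=dR-\pi^*D$. Both have zero push-forward, so they are orthogonal to every pullback from $X$. Using \eqref{eq:toric} we find
\[
-Z^2=-d^2C_1^2\le d^2I,\qquad -Y^2=dD^2-d^2R^2\le4d^2w,\qquad Z\cdot Y=d(dI-w).
\]
By the Hodge index theorem, the intersection form is negative semidefinite on the orthogonal complement of the pullback of an ample class. The Cauchy--Schwarz inequality now yields
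\[
(w-dI)^2\le4d^2Iw.
\]
By \eqref{eq:few}, the left side is at least $49w^2/64$ and the right side is at most $w^2/2$. This contradiction shows that $R=0$.

\medskip\noindent\emph{The unramified case.}
By purity, $\pi$ is \'etale over $\Gm^2$. Hence $\C(W)$ is generated by the monomials $x^pz^r$ with $(p,r)$ in a lattice containing $\Z^2$ with index $d$. Restricting these units to $C_1$, whose function field is $\C(x)$, we see that $p$ is always an integer. Thus $\C(W)=\C(x,z^{1/d})$.

Being integral, $G$ lies in $\C[x^{\pm1},z^{\pm1/d}]$. By the remark on valuations at the start of the proof, all its monomials have weight in $[-\varepsilon,\varepsilon]$. Finally, $g$ is obtained from $G$ by specializing $z^{1/d}$ to a root of unity. So for each exponent $p$ of $g$ there is $r\in\frac1d\Z$ with $|r-\alpha p|\le\varepsilon$, and we may take $m=d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounded}]
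Put $\varepsilon=1/(64d^4)$ and $\delta=\varepsilon/s$. Let $\Sigma$ be the support of $g$ and $T=\#\Sigma$. Consider the sets
\begin{align*}
\mathcal A&=\{\alpha\in\R/\Z:\dist(\alpha h,\Z)\le\delta\text{ for all }h\in H\},\\
\mathcal B&=\{\beta\in\R/\Z:\dist(\beta p,\Z)\le1/6\text{ for all }p\in\Sigma\},
\end{align*}
and write $|\cdot|$ for Lebesgue measure. Cut $(\R/\Z)^H$ into at most $\delta^{-l}$ cubes of side $\delta$. The preimage of one of them under $\alpha\mapsto(\alpha h)_{h\in H}$ has measure at least $\delta^l$, and differences of its elements lie in $\mathcal A$. So $|\mathcal A|\ge\delta^l$.

Let $\alpha\in\R$ represent a point of $\mathcal A$. Every exponent $p$ of $A_i$ satisfies $\dist(\alpha p,\Z)\le i\varepsilon$. Replace each $x^p$ in $f$ by $x^pz^r$, where $r$ is the integer nearest to $\alpha p$. Lemma \ref{lem:lift} applies to the resulting polynomial, and shows that $m\alpha\in\mathcal B$ for some $1\le m\le d$. Taking preimages under multiplication by $m$ preserves the measure, so $d|\mathcal B|\ge\delta^l$.

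For $\beta\in\mathcal B$ the sum $\sum_{p\in\Sigma}\exp(2\pi i\beta p)$ has real part at least $T/2$. By Parseval's identity,
\[
T=\int_0^1\Big|\sum_{p\in\Sigma}\exp(2\pi i\beta p)\Big|^2\,\mathrm d\beta\ge\frac{\delta^l}{d}\cdot\frac{T^2}4 .
\]
Hence $T\le4d\delta^{-l}$, as required.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
If $l=1$, then $\phi\in\C[y]$ and there is nothing to prove, so let $l\ge2$. The number of terms in $x$ is submultiplicative, and $\prod_i(2e_il)^{13e_il^2}\le(2el)^{13el^2}$ when $\sum e_i=e$. We may therefore assume that $\phi$ is irreducible in $\C(x)[y]$.

Choose $q_0\in\C[x]$ such that $q_0\phi$ is an irreducible element of $\C[x,y]$. By Gauss's lemma it divides $f$, and we may take $q_0=1$ if $f$ is monic. Apply Proposition \ref{prop:lower} to $q_0\phi$. In case (a) this polynomial has at most $(2l)^{(l-1)(l-2)}+1$ terms in $x$, and we are done.

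In case (b), let $H$ be the support of $f$ and $a=\lc(f)$. Over an algebraic closure of $\C(x)$, write
\[
f^*=a\prod_{i=1}^d(y-\beta_i),\qquad\phi=\prod_{i=1}^e(y-\beta_i),\qquad e\le d\le d_0.
\]
Fix $c\in\C$ and put $\gamma_i=a(c-\beta_i)$. For $j\ge1$, the $j$-th elementary symmetric function of the $\gamma_i$ is $a^{j-1}$ times the coefficient of $y^{d-j}$ in $f^*(x,c+y)$. It is thus a polynomial in $x$ whose exponents are sums of $j$ elements of $H$. Now consider
\[
\prod_{\substack{J\subseteq\{1,\dots,d\}\\ \#J=e}}\Big(y-\prod_{i\in J}\gamma_i\Big),
\]
which is monic of degree $d'=\binom de$. Its coefficient of $y^{d'-i}$ is a symmetric form of degree $ie$ in $\gamma_1,\dots,\gamma_d$. Hence this coefficient is a polynomial in $x$ whose exponents are sums of $ie$ elements of $H$.

One of the roots is $\gamma_1\cdots\gamma_e=a^e\phi(x,c)$. It lies in $\C(x)$ and is integral over $\C[x]$, so it is a polynomial. By Proposition \ref{prop:bounded} with $s=e$, it has at most $4(64e)^l(d')^{4l+1}$ terms. As $c$ is arbitrary, $a^e\phi$ lies in $\C[x,y]$, and a general choice of $c$ shows that its number of terms in $x$ obeys the same bound. We take $q=a^e$, which is $1$ when $f$ is monic.

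It remains to estimate the bound. From $l!\le l^{l-1}$ and $8l^2\le2^{2l+1}$ we get $d_0\le(2el)^{2l+1}$, so $d'\le(2el)^{e(2l+1)}$. Also $4(64e)^l\le(2el)^{3l+1}$. Finally, for $l\ge2$,
\[
3l+1+e(2l+1)(4l+1)\le e(8l^2+9l+2)\le13el^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:rat}]
Apply Theorem \ref{thm:factor} to $\phi=y-g(x)$. The polynomial $qy-qg$ has at most $B(l)$ terms in $x$, so $q$ and $qg$ are polynomials with at most $B(l)$ terms. If $f$ is monic, then $q=1$.
\end{proof}

\section{Proofs of the remaining assertions}

\begin{proof}[Proof of Corollary \ref{cor:comp}]
Write $p=p_1/p_2$ with polynomials $p_1,p_2$. Then $g$ is a root of $p_1(y)Q(x)-p_2(y)P(x)$. This polynomial has at most $l$ terms in $x$, and it is nonzero because $p$ is non-constant. So Theorem \ref{thm:rat} applies. For the second assertion, apply Theorem \ref{thm:main} to $p(y)-p(g(x))$, divided by the leading coefficient of $p$.
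\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibre}]
There are only countably many possible supports. Hence there is a set $H$ with $\#H\le l$ which is the support of a multiple of $g(x)-c$ for infinitely many $c$. For $h\in H$, take the remainder of $x^h$ on division by $g(x)-y$ with respect to $x$. The coefficients of these remainders form a matrix over $\C[y]$, whose rank is less than $\#H$ at infinitely many values $y=c$. So its rank over $\C(y)$ is less than $\#H$. This gives polynomials $a_h(y)$, not all zero, with $\sum_{h\in H}a_h(g(x))x^h=0$, and Theorem \ref{thm:rat} applies.
\end{proof}

\end{document}
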